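\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sD}{\mathcal D}
\newcommand{\tW}{\mathsf W}
\newcommand{\tD}{\mathsf D}
\newcommand{\tP}{\mathsf P}
\newcommand{\tQ}{\mathsf Q}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title[The Euler characteristic bounds percolation thresholds]{The Euler characteristic as a bound for percolation thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The zero of the mean Euler characteristic is widely used to estimate percolation thresholds, and simulations suggest that it is often a bound. We prove this for site percolation on every periodic edge-to-edge tiling of the plane by convex polygons with a common number of sides, a class which contains all eleven Laves lattices. In particular, every such tiling by quadrilaterals has threshold strictly below $(\sqrt5-1)/2$. The proof interpolates to a self-matching model and counts the four interfaces that end at a pivotal site. For the square lattice the same count also gives a lower bound. We obtain $0.57\le p_c<0.6181$ without the help of a computer, and we draw consequences for fractal percolation.
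\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Site percolation on an infinite graph $\Lambda$ is a random colouring with one parameter $p\in[0,1]$. Each vertex, or \emph{site}, is black with probability $p$ and white with probability $q:=1-p$, independently of the others. The threshold $p_c(\Lambda)$ is the infimum of those $p$ for which an infinite black cluster exists. Throughout, a \emph{lattice} is the graph of a locally finite edge-to-edge tiling of the plane by convex polygons (its \emph{faces}, with all angles less than $\pi$) that is invariant under two independent translations. Adding all diagonals of all faces gives the \emph{matching lattice} $\Lambda^*$, and
\begin{align}\label{eq:matching}
 p_c(\Lambda)+p_c(\Lambda^*)=1,
\end{align}
see \cite{SE64,Rus81,Kes82} and, for the general case, \cite{GL-hyp}.

Few thresholds are known exactly, and rigorous bounds tend to be far from the numerical values. For the square lattice, where $p_c\approx0.592746$ \cite{Jac15}, the best published bounds we know of are
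\begin{align}\label{eq:old}
 0.556\le p_c(\Z^2)\le 0.666894 .
\end{align}
The lower one is due to van den Berg and Ermakov \cite{BE96}. The upper one is due to Wierman and Oberly \cite{WO22}, who improved the bound $0.679492$ of \cite{W95}.

Mecke and Wagner \cite{MW91} proposed to locate thresholds by a purely local quantity. Form the complex of those sites, edges and faces of $\Lambda$ all of whose vertices are black, and let $\chi_\Lambda(p)$ be its mean Euler characteristic per site. This is the matching polynomial of Sykes and Essam \cite{SE64}. It has one zero $p_0(\Lambda)$ in $(0,1)$. For the matching lattice the corresponding polynomial is $-\chi_\Lambda(1-p)$, with zero $p_0(\Lambda^*)=1-p_0(\Lambda)$. If every face has $k$ sides, then $k\in\{3,4,5,6\}$ by Euler's formula,
\begin{align}\label{eq:chi}
 \chi_\Lambda(p)=p-\frac{k}{k-2}\,p^2+\frac{2}{k-2}\,p^k ,
\end{align}
and the zeros for these four values of $k$ are
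\[
 \tfrac12,\qquad \tfrac{\sqrt5-1}2\approx0.6180,\qquad \approx0.6914,\qquad \approx0.7413 .
\]

Neher, Mecke and Wagner \cite{NMW08} compared $p_0$ with simulated thresholds. They found $p_c\le p_0$ for the Archimedean lattices, for their duals (the Laves lattices) and for many others, although they also met exceptions. Related observations have been made for continuum models \cite{KSM17} and for homological percolation \cite{BS20}. Klatt and Winter \cite{KW} state the rule in the form that $p_0$ is an upper bound when $p_c>\frac12$ and a lower bound when $p_c<\frac12$. They point out that it has been derived only for self-matching lattices, where it follows from symmetry. For an individual lattice it can of course be checked if $p_c$ is known exactly or has been bounded tightly enough. Our main result proves the rule for an infinite class of unsolved models.

\begin{thm}\label{thm:main}
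Let $\Lambda$ be a lattice all of whose faces have the same number $k$ of sides. Then
\[
 p_c(\Lambda)\le p_0(\Lambda)\qquad\text{and}\qquad p_c(\Lambda^*)\ge p_0(\Lambda^*),
\]
with equality if and only if $k=3$.
\end{thm}

No symmetry beyond periodicity is assumed, and the vertex degrees are arbitrary. The theorem covers all eleven Laves lattices and all periodic rhombus tilings. The new cases are $k=4$ and $k=5$, each of which contains infinitely many lattices. The case $k=3$ is the self-matching one. For $k=6$ the only graph is the hexagonal lattice, and there we quote Wierman's bound $p_c<0.739297$ \cite{W22}.

For quadrilaterals the bound already holds in finite volume and needs no periodicity. A \emph{disc} is a finite edge-to-edge union of convex polygons that is homeomorphic to a closed disc, together with four distinct marked boundary vertices. The marked vertices cut the boundary into four closed \emph{sides}.

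\begin{thm}\label{thm:finite}
Consider site percolation with $p=(\sqrt5-1)/2$ on a disc whose faces are quadrilaterals. For each of the two pairs of opposite sides, take the probability that the pair is joined by a black path. The sum of these two probabilities is at least $1$.
\end{thm}

On the square lattice our method also works in the opposite direction, and it improves both bounds in \eqref{eq:old}.

\begin{thm}\label{thm:square}
The site percolation threshold of the square lattice satisfies
\[
 0.57\le p_c(\Z^2)<\frac{\sqrt5-1}{2}.
\]
\end{thm}

In the proofs we put an extra vertex into each face and colour it black with probability $s$. The value $s=0$ gives $\Lambda$, while $s=\frac12$ gives a self-matching model. We then compare pivotal sites with pivotal faces. This framework is not new. Such comparisons underlie the strict inequalities of Aizenman and Grimmett \cite{AG91}, and they were carried out for facial sites by Grimmett and Li \cite{GL-match}. Beffara \cite{Bef08} studied related interpolations on the centred square lattice, and Chayes and Schonmann \cite{CS00} obtained explicit slope bounds for mixed site-bond percolation.

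The additional ingredient here is a counting identity. Exactly four interfaces run from the boundary of a disc to a pivotal site, and we credit each of them to the face through which it arrives. The credit of a face can be computed conditionally on everything outside that face. For quadrilaterals the resulting differential inequality has the zero curve of the mean Euler characteristic as an exact solution.

\section{Relation with fractal percolation}\label{sec:fractal}

In planar fractal percolation the unit square is cut into $M^2$ equal squares, each of which is retained with probability $p$, and the procedure is repeated in the retained squares. Let $p_c(M)$ be the threshold for the limit set to cross the square. Chayes and Chayes \cite{CC89} proved that
\begin{align}\label{eq:CC}
 p_c(M)\ge p_c(\Z^2)\quad\text{for all }M\ge2,\qquad \lim_{M\to\infty}p_c(M)=p_c(\Z^2).
\end{align}
Klatt and Winter \cite{KW} computed the rescaled limit of the expected Euler characteristics of the closed complements of the construction steps. Its zero $p_1(M)$ is the root in $(0,1)$ of
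\begin{align}\label{eq:p1}
 p^3+(M-1)p^2+(M-1)p-M .
\end{align}
They showed that $p_1(M)<p_c(M)$ for $M=2,3$. From the numerical value of $p_c(\Z^2)$ they inferred that the order is reversed for large $M$. The bounds \eqref{eq:old} are too weak to confirm this, but Theorem~\ref{thm:square} does so. It also raises the general lower bound $0.556$ for $p_c(M)$.

\begin{cor}
For every $M\ge2$ one has $p_c(M)\ge0.57$. For all sufficiently large $M$ one has $p_c(M)<p_1(M)$.
\end{cor}

\begin{proof}
The polynomial \eqref{eq:p1} is increasing on $(0,1)$, and at $p=(\sqrt5-1)/2$ it equals $p^3-1<0$. Hence $p_1(M)>(\sqrt5-1)/2$ for all $M$. Both claims now follow from \eqref{eq:CC} and Theorem~\ref{thm:square}.
\end{proof}

\section{Outlook and outline}

Some hypothesis on the faces is needed in Theorem~\ref{thm:main}. Insert a new site into a triangular face and join it to the three corners. This does not change $p_c$, but it adds $pq(1-2p)$ to the expected Euler characteristic. Repeating the operation periodically in the kagome lattice drives $p_0$ to $\frac12$, while $p_c$ stays above $0.65$. We do not know the right condition for lattices with faces of several sizes. In particular, our argument does not establish the rule for Archimedean lattices such as $(3^2,4,3,4)$ and $(3^4,6)$. One would have to show that their triangular faces receive a fair share of the interfaces.

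\paragraph{Outline.} Section~\ref{sec:setup} introduces the interpolating model and the counting identity. In Section~\ref{sec:upper} we treat quadrilaterals and pentagons and prove Theorems~\ref{thm:main} and~\ref{thm:finite}. The lower bound in Theorem~\ref{thm:square} is derived in Section~\ref{sec:lower}. Two propositions needed for quadrilaterals are proved in Section~\ref{sec:last}.

\section{Site percolation as a colouring of a triangulation}\label{sec:setup}

Let $\sD$ be a disc. Into each face insert a \emph{centre} and join it to the corners of that face. Outside $\sD$ add a cycle of four \emph{terminals} $L,T,R,B$, in this order, and join each terminal to all sites of one side. The result is a triangulation $H$ of a quadrilateral. Triangles that contain a terminal are called \emph{outer}. Every other triangle lies in a face of $\sD$.

The terminals $L,R$ are black, and $T,B$ are white. Sites are black with probability $p$ and centres with probability $s$, all independently. We write
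\[
 q:=1-p,\qquad r:=1-s,\qquad m:=rp+sq .
\]
As in the game of Hex, there is either a black path from $L$ to $R$ or a white path from $T$ to $B$, but not both. Let $\Theta(p,s)$ be the probability of the black path. Then $\Theta(p,0)$ is a crossing probability for ordinary site percolation on $\sD$.

A vertex $v$ is \emph{pivotal} if its colour decides which of the two paths exists. Let $\pi_v$ be the probability of this event. By Russo's formula, $\partial_p\Theta$ is the sum of $\pi_v$ over all sites, and $\partial_s\Theta$ is the sum over all centres. A shortest black crossing contains all black pivotal vertices, but only one neighbour of $L$ and one of $R$. The same holds for white crossings. Therefore, for $p\ge\frac12$,
\begin{align}\label{eq:bd}
 \sum_{v\in\partial\sD}\pi_v\le\frac{2\Theta}{p}+\frac{2(1-\Theta)}{q}\le\frac2q .
\end{align}

Let $\Theta'$ be defined like $\Theta$, with the labels of the terminals rotated by one step. Exchanging the colours shows that
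\begin{align}\label{eq:selfdual}
 \Theta(\tfrac12,\tfrac12)+\Theta'(\tfrac12,\tfrac12)=1 .
\end{align}
We will use that on a quasi-transitive graph, for $p<p_c$, the probability that a given site is joined by a black path to distance $n$ decays exponentially in $n$ \cite{Men86,AB87,AV08}.

\begin{lem}\label{lem:criterion}
Suppose that $\Theta(p,0)\ge\Theta(\frac12,\frac12)-\frac14$ for every disc made of faces of the lattice $\Lambda$. Then $p_c(\Lambda)\le p$.
\end{lem}

\begin{proof}
Take a cycle of $\Lambda$ that follows the boundary of a square of side $n$ at bounded distance, and mark four sites near the corners. The enclosed disc has $O(n^2)$ sites, and its opposite sides are at distance of order $n$. By \eqref{eq:selfdual}, one of the two labellings has $\Theta(p,0)\ge\frac14$. For large $n$ this is impossible if $p<p_c(\Lambda)$.
\end{proof}

\paragraph*{Interfaces.} The \emph{block} of a face consists of its corners and its centre. Let $U$ be either a single site or a block, and fix the colours of $H-U$. For a terminal $X$, let $C_X$ be its monochromatic cluster in $H-U$. Suppose that all four clusters are adjacent to $U$.

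From each edge $XY$ between consecutive terminals start a curve that passes from triangle to triangle through two-coloured edges. Stop it when it enters a triangle with a vertex in $U$, and join it to this vertex. A triangle disjoint from $U$ has zero or two two-coloured edges, so the four curves are well defined and are disjoint apart from their endpoints. None of them can leave through another edge between terminals, because it would then cut off a cluster from $U$. The vertices along the two banks of the curve from $XY$ belong to $C_X$ and $C_Y$.

The four curves divide the part of the quadrilateral outside the given site or face into four \emph{sectors}, one for each terminal. The cluster $C_X$ lies in sector $X$. An edge of $H-U$ between different sectors joins $C_X$ to $C_Y$ for two consecutive terminals $X,Y$. In particular, opposite sectors are not adjacent.

We first apply this with $U=\{v\}$. The site $v$ is pivotal exactly when all four clusters are adjacent to it. In that case call a vertex \emph{anchored} if it belongs to one of the four clusters. A \emph{contact} at $v$ is a triangle at $v$ whose other two vertices are anchored and have different colours. These are precisely the last triangles of the four curves, which gives the following statement.

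\begin{lem}\label{lem:four}
At every pivotal site there are exactly four contacts, one for each pair of consecutive terminals. They cut the cycle of neighbours of the site into four intervals, which lie in the sectors $L,T,R,B$ in this order. In particular, $4\,\partial_p\Theta$ is the expected number of contacts, summed over all sites.
\end{lem}

\paragraph*{Boundary conditions.} Now let $U$ be the block of a face $f$ with $k$ corners and centre $z$. A colouring $\xi$ of $H-U$ is a \emph{boundary condition} for $f$. Let $A_X=A_X(f)$ be the set of corners adjacent to $C_X$. A corner is \emph{attached} if it lies in some $A_X$. Conditionally on $\xi$, we define
\begin{align*}
 I_f&:=\text{the probability that $z$ is pivotal},\\
 J_f&:=\text{the expected number of contacts that lie in $f$},\\
 S_f&:=\text{the expected number of pivotal corners of $f$}.
\end{align*}
Here contacts are counted at all corners of $f$. All three quantities vanish if some $A_X$ is empty. Otherwise we call $\xi$ \emph{active}.

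\begin{lem}\label{lem:arcs}
Let $\xi$ be active.
\begin{itemize}
\item[(i)] The boundary of $f$ is the union of four consecutive closed arcs of integer lengths $\ell_L,\ell_T,\ell_R,\ell_B\ge0$ with sum $k$. The set $A_X$ is contained in arc $X$ and contains its endpoints.
\item[(ii)] If $z$ is black, there is a black crossing if and only if $A_L$ and $A_R$ each contain a black corner. If $z$ is white, there is a white crossing if and only if $A_T$ and $A_B$ each contain a white corner.
\item[(iii)] The centre is pivotal if and only if each $A_X$ contains a corner of the colour of $X$. Four such corners are necessarily distinct.
\end{itemize}
\end{lem}

\begin{proof}
The arcs in (i) are the parts of the boundary of $f$ that border the four sectors. No crossing avoids the block, since colouring the whole block in the other colour produces a crossing of that colour. A crossing enters and leaves the block at corners, and $z$ is adjacent to all corners. This proves (ii), and the first claim in (iii) follows. A black corner in $A_L\cap A_R$ or a white corner in $A_T\cap A_B$ would give a crossing that does not use $z$.
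\end{proof}

We now count contacts. Let $\xi$ be active with at least two attached corners. Suppose that $z$ is white and that each corner is black with probability $x$. Choose $X\in\{T,B\}$, and let $X'$ be the other white terminal. Choose also a corner $v\in A_X$ and one of the two directions around $f$, and let $u$ be the next attached corner after $v$. Provided that $u\in A_X\cup A_L\cup A_R$, consider the event that
\begin{align}\label{eq:event}
 \begin{array}{l}
 \text{$A_X\setminus\{v\}$ is black, all corners after $v$ up to and including $u$}\\
 \text{are black, and some corner of $A_{X'}\setminus\{v\}$ is white.}
 \end{array}
\end{align}
Write the sum of the probabilities of all these events as $x(1-x)\,j(x)$. Define $j^*$ in the same way for the \emph{dual} boundary condition, in which the roles of black and white are exchanged.

\begin{lem}\label{lem:count}
One has $J_f\ge pq\,\big(r\,j(p)+s\,j^*(q)\big)$.
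\end{lem}

\begin{proof}
On the event \eqref{eq:event} the corner $v$ is pivotal by Lemma~\ref{lem:arcs}(ii), and $z$ is anchored to $X'$. The corner $u$ is anchored too. This is clear if $u\in A_L\cup A_R$. If $u\in A_X$, colour $v$ black. Then there is a black crossing, and it passes through $u$, because making $u$ white creates a white crossing. One of its two halves from $u$ avoids $v$.

Hence the triangle formed by $v$, $z$ and the corner following $v$ is a contact. For fixed $v$ and fixed direction, the events for $X=T$ and $X=B$ are disjoint. This gives the term for a white centre. The other term follows by exchanging colours.
\end{proof}

Suppose that $I_f>0$ and that all corners are attached. By Lemma~\ref{lem:arcs}(iii),
\begin{align}\label{eq:admissible}
 \text{no two consecutive arcs have length $0$, and all lengths are at most $k-2$.}
\end{align}
Put $n_X:=|A_{X'}\setminus A_X|$ and $\gamma(n):=(1-x^n)/(1-x)$. Separating the steps from $v$ to $u$ within arc $X$ from those that leave it, we get
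\begin{align}\label{eq:j}
 j(x)=\sum_{X\in\{T,B\}}\Big(2\ell_X\,x^{\ell_X-1}\gamma(n_X)
 +x^{\ell_X}\sum_{Y\in\{L,R\}:\,\ell_Y\ge1}\gamma\big(n_X-\ind\{\ell_Y=1\}\big)\Big).
\end{align}

\section{Upper bounds by interpolation}\label{sec:upper}

\paragraph*{The case $k=4$.} Let all faces of $\sD$ be quadrilaterals. If $I_f>0$, then all four corners are attached. Up to the reflections $L\leftrightarrow R$ and $T\leftrightarrow B$, condition \eqref{eq:admissible} leaves the seven \emph{types} in Table~\ref{tab:quad}, where a star denotes the dual type. We have $I_f=\iota\,p^2q^2$, where $\iota$ counts the alternating colourings of the corners for which the centre is pivotal. The fourth column lists the contributions of the four edges of $f$ to \eqref{eq:j}. The last column gives
\[
 \sigma:=r\,j(p)+s\,j^*(q)-\iota\,(2+4m).
\]

\begin{table}[ht]
\[
\begin{array}{l|c|c|l|l|c}
\text{type}&(\ell_L,\ell_T,\ell_R,\ell_B)&\iota&\text{edge terms}&j(x)&\sigma\\ \hline
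\tW  &(1,1,1,1)&2&2x,\ 2+2x,\ 2x,\ 2+2x&4+8x&0\\
\tD  &(0,2,0,2)&1&2x,\ 2x,\ 2x,\ 2x&8x&2(p-q)\\
\tD^*&(2,0,2,0)&1&1,\ 1,\ 1,\ 1&4&-2(p-q)\\
\tP  &(0,1,1,2)&1&2+2x,\ x,\ 2x,\ 2x&2+7x&p(2+r)\\
\tP^*&(1,1,2,0)&1&1,\ 2,\ x,\ 1+x&4+2x&q(2+s)\\
\tQ  &(0,1,2,1)&1&2,\ x,\ x,\ 2&4+2x&2q\\
\tQ^*&(1,2,1,0)&1&1+x,\ 2x,\ 2x,\ 1+x&2+6x&2p
\end{array}
\]
\caption{\label{tab:quad}Boundary conditions of a quadrilateral with $I_f>0$.}
\end{table}

By Lemma~\ref{lem:count},
\begin{align}\label{eq:surplus}
 J_f\ge\frac{2(1+2m)}{pq}\,I_f+pq\,\sigma .
\end{align}
The coefficient of $I_f$ is tied to the Euler characteristic. A black centre connects two black corners that are not already connected within the face only if the corners alternate in colour. Counting it as one more edge in this case, we obtain from \eqref{eq:chi} the mean Euler characteristic $pq\,e(p,s)$ of the interpolating model, where
\begin{align}\label{eq:e}
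 e(p,s):=1-p-p^2-2spq,\qquad \partial_pe=-(1+2m),\qquad \partial_se=-2pq .
\end{align}
Thus $\sigma\ge0$ is what is needed to make $\Theta$ monotone along the level lines of $e$. For $p>\frac12$ it fails for type $\tD^*$ only, and this deficit will be paid by neighbouring faces.

Call a contact at $v$ \emph{rich} if it is an outer triangle, or if it lies in a face $g$ with $v\in A_T(g)\cap A_B(g)$. Let $Z$ be the expected number of rich contacts.

\begin{prop}\label{prop:rich}
For $s\le\frac12$,
\[
 Z\ge q^2(1-ps)\sum_f\big(4\,\P(f\text{ has type }\tD^*)-\P(f\text{ has type }\tP^*)\big).
\]
\end{prop}

The second proposition is needed only for the strict inequality. Call a face \emph{good} if it has type $\tP$, $\tP^*$, $\tQ$ or $\tQ^*$, or if $I_f=0<J_f$.

\begin{prop}\label{prop:good}
There is a constant $C$, depending only on the maximal degree of $\sD$, such that for $p\in[\frac12,\frac23]$ and $s\in[\frac14,\frac12]$,
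\[
 \partial_s\Theta\le C+C\sum_f\P(f\text{ is good}).
\]
\end{prop}

Both propositions are proved in Section~\ref{sec:last}. We also need a local observation. Let $f$ have corners $a,b,c,d$ in cyclic order, and let $a$ be pivotal. If $b$ and $d$ have different colours, then at most one contact at $a$ lies in $f$. If $b$ and $d$ have the same colour and $z$ or $c$ shares it, then $b$ and $d$ are in the same sector, so no contact at $a$ lies in $f$. The remaining colourings have probability $p^2qr+q^2ps=pqm$. Hence
\begin{align}\label{eq:onecorner}
 \text{a single corner contributes at most $2pq(1+m)$ to $J_f$.}
\end{align}

\begin{thm}\label{thm:diff}
Let $p\ge\frac12$, $0\le s\le\frac12$ and $e(p,s)\ge0$. Then
\begin{align}\label{eq:diff}
 \partial_p\Theta\ge\frac{1+2m}{2pq}\,\partial_s\Theta .
\end{align}
Moreover, there is an $\eps_0>0$, depending only on the maximal degree, such that for $s\ge\frac14$ and $0\le\eps\le\eps_0$ the term $\eps(\partial_s\Theta-C)$ may be added on the right.
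\end{thm}

\begin{proof}
The assumptions imply $m\le p<0.62$. Put
\[
 \beta:=\frac{p-q}{2(p+qs)}\in[0,\tfrac15].
\]
The condition $e(p,s)\ge0$ is equivalent to $q(1-ps)\ge p(p+qs)$, and so it gives $\beta q^2(1-ps)\ge pq(p-q)/2$. Let $Z_f$ be the part of $J_f$ that comes from rich contacts. Lemma~\ref{lem:four} and Proposition~\ref{prop:rich} yield
\[
 4\,\partial_p\Theta\ge\sum_f\E(J_f-\beta Z_f)+\beta Z\ge\frac{2(1+2m)}{pq}\,\partial_s\Theta+\sum_f\E G_f,
\]
where
\[
 G_f:=J_f-\frac{2(1+2m)}{pq}I_f-\beta Z_f+\frac{pq(p-q)}2\big(4\cdot\ind\{\text{type }\tD^*\}-\ind\{\text{type }\tP^*\}\big).
\]
We check with \eqref{eq:surplus} that $G_f\ge0$ for every boundary condition.

If $I_f=0$, then $G_f\ge\frac45J_f$.

For the types $\tW,\tD^*,\tP^*,\tQ^*$ the sets $A_T$ and $A_B$ are disjoint, so $Z_f=0$. Table~\ref{tab:quad} gives $G_f\ge0$ for the first two of them and $G_f\ge pq/10$ for the other two.

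For the types $\tP$ and $\tQ$ the set $A_T\cap A_B$ is a single corner. By \eqref{eq:onecorner} we have $\beta Z_f\le0.65\,pq$, while $\sigma\ge0.76$. Hence $G_f\ge pq/10$.

For type $\tD$ we have $A_L=\{a\}$, $A_R=\{c\}$ and $A_T\cap A_B=\{a,c\}$. The corner $a$ can be pivotal only if $c$ is black. By the observation preceding \eqref{eq:onecorner}, it contributes at most $p(2pq+2q^2s)$ to $Z_f$, and so does $c$. Thus $\beta Z_f\le4\beta pq(p+qs)=pq\,\sigma$, and $G_f\ge0$.

This proves \eqref{eq:diff}. If $s\ge\frac14$ and $J_f>0$, then $J_f\ge q^3/4$. So on good faces $G_f$ is bounded below by an absolute constant. Proposition~\ref{prop:good} then gives $\sum_f\E G_f\ge4\eps_0\max\{0,\partial_s\Theta-C\}$ for a suitable $\eps_0>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The curve $e(p,s)=0$ joins $(\frac12,\frac12)$ to $(\frac{\sqrt5-1}2,0)$. By \eqref{eq:e} and \eqref{eq:diff}, neither $\Theta$ nor $\Theta'$ decreases along it. The claim follows from \eqref{eq:selfdual}.
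\end{proof}

\paragraph*{The case $k=5$.} For pentagons no exchange between faces is needed.

\begin{prop}\label{prop:pent}
If all faces of $\sD$ are pentagons and $p\ge\frac12$, then
\[
 4pq\,\partial_p\Theta\ge\big(1+\tfrac{11}4p+4s(q-p)\big)\,\partial_s\Theta .
\]
\end{prop}

\begin{proof}
Let $I_f>0$. When the corners are black with probability $x$, write the probability that the centre is pivotal as $x^2(1-x)^2\iota(x)$. We claim that
\begin{align}\label{eq:rho}
 j(x)\ge\rho(x)\,\iota(x)\quad\text{on }[0,1],\qquad\text{where }\rho(x):=\tfrac14\min\{4+11x,\,21x-1\}.
\end{align}

Suppose first that all five corners are attached. Up to reflections, \eqref{eq:admissible} leaves the twelve cases in Table~\ref{tab:pent}. There $\iota$ is read off from Lemma~\ref{lem:arcs}(iii), and $j$ from \eqref{eq:j}. In the first eight rows the fourth column is nonnegative on $[0,1]$. In the last four rows it is nonnegative on $[\frac12,1]$, and the fifth column is nonnegative on $[0,\frac12]$.

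\begin{table}[ht]
\[
\begin{array}{c|c|l|l|l}
(\ell_L,\ell_T,\ell_R,\ell_B)&\iota(x)&j(x)&4j-(4+11x)\iota&4j-(21x-1)\iota\\ \hline
(0,1,1,3)&1+x&2+3x+9x^2&4-3x+25x^2&\\
(0,1,2,2)&2&2+7x+2x^2&6x+8x^2&\\
(0,1,3,1)&2-x&4+2x&8-10x+11x^2&\\
(1,1,3,0)&2-x&4+2x&8-10x+11x^2&\\
(1,2,2,0)&2&2+6x+2x^2&2x+8x^2&\\
(1,3,1,0)&1+x&2+2x+8x^2&4-7x+21x^2&\\
(2,0,3,0)&2-x&4&8-18x+11x^2&\\
(2,1,2,0)&3-x&4+4x&4-13x+11x^2&\\
(0,2,0,3)&1+x&4x+10x^2&-4+x+29x^2&1-4x+19x^2\\
(0,2,1,2)&2+x&8x+10x^2&-8+6x+29x^2&2-9x+19x^2\\
(1,1,1,2)&3+x&2+8x+10x^2&-4-5x+29x^2&11-30x+19x^2\\
(1,1,2,1)&4-x&4+8x+2x^2&-8x+19x^2&20-53x+29x^2
\end{array}
\]
\caption{\label{tab:pent}Pentagons with five attached corners and $I_f>0$.}
\end{table}

Otherwise exactly one corner is unattached. Deleting it gives one of the types in Table~\ref{tab:quad}, with the same $\iota$. By \eqref{eq:event}, $j$ is obtained by multiplying one of the four edge terms by $x$. The result is at least $2+8x$ for type $\tW$, at least $3+x$ for type $\tD^*$, and at least $6x$ for the other five types. This proves \eqref{eq:rho}.

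Apply \eqref{eq:rho} to the boundary condition at $x=p$ and to its dual at $x=q$. Lemma~\ref{lem:count} gives $pq\,J_f\ge(r\rho(p)+s\rho(q))\,I_f$. For $p\ge\frac12$ the bracket equals $1+\frac{11}4p+4s(q-p)$. It remains to take expectations, sum over $f$ and use Lemma~\ref{lem:four}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:matching} it suffices to treat $\Lambda$. If $k=3$, then $\Lambda=\Lambda^*$ and $p_c=p_0=\frac12$. If $k=6$, then all degrees equal $3$ and $\Lambda$ is the hexagonal lattice. In this case $p_c<0.739297$ by \cite{W22}, whereas $p_0>0.74$.

Let $k=4$. For small $\eta>0$ define $p(s)$, $0\le s\le\frac12$, by
\[
 e(p(s),s)=\eta\min\{\tfrac12-s,\tfrac14\}.
\]
Then $p(\frac12)=\frac12$, $p(s)\ge\frac12$ and $p(0)<p_0$. We follow this curve as $s$ decreases. For $s>\frac14$ we have
\[
 -\frac1{p'(s)}=\frac{1+2m}{2pq-\eta}=\frac{1+2m}{2pq}+\eps,\qquad 0\le\eps=O(\eta).
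\]
By the second part of Theorem~\ref{thm:diff}, $\Theta$ decreases by at most $O(\eta)$ on this part of the curve, uniformly over all discs in $\Lambda$. For $s<\frac14$ it does not decrease, by \eqref{eq:diff}. If $\eta$ is small enough, Lemma~\ref{lem:criterion} gives $p_c(\Lambda)\le p(0)<p_0$.

Let $k=5$. For $p\ge\frac12$ define $s(p)$ by
\[
 4pq\,s(p)=\frac12-\int_{1/2}^p\Big(1+\frac{11}4x\Big)\,dx .
\]
Then $s(\frac12)=\frac12$ and $-4pq\,s'=1+\frac{11}4p+4s(q-p)$. At $p=0.69$ the integral equals $0.19\cdot2.63625>\frac12$. So $s(p)$ stays in $[0,1]$ until it vanishes at some $p_*<0.69$. By Proposition~\ref{prop:pent}, $\Theta(p,s(p))$ is nondecreasing on $[\frac12,p_*]$, and Lemma~\ref{lem:criterion} gives $p_c(\Lambda)<0.69<p_0$.
\end{proof}

\section{A lower bound for the square lattice}\label{sec:lower}

On $\Z^2$ each pivotal site has four contacts and also four faces, so $J_f$ and $S_f$ agree on average. We will see that $J_f$ is distinctly smaller than $S_f$ unless the centre can be pivotal. For this we need the converse of Lemma~\ref{lem:count}.

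\begin{lem}\label{lem:exact}
If $f$ is a quadrilateral and all four arcs have length at most $2$, then equality holds in Lemma~\ref{lem:count}.
\end{lem}

\begin{proof}
Let the corners be $a,b,c,d$, and let $abz$ be a contact at $a$ with $z$ white. Then $b$ is black and anchored. Since $z$ is anchored and $a$ is pivotal, we can name the white terminals so that $A_{X'}\setminus\{a\}$ contains a white corner, $a\in A_X$, and $A_X\setminus\{a\}$ is black. If $b\in A_X\cup A_L\cup A_R$, the contact is counted in \eqref{eq:event}. Suppose not. Then $b$ is the middle corner of an arc with endpoints $a$ and $c$, and so $c\in A_L\cup A_R$.

Assume that $c$ is white. A black path in $H-a$ from $b$ to a terminal must return to the block, since $b\notin A_L\cup A_R$, and it can do so only at $d$. Its part from $b$ to $d$, closed up through $z$, is a cycle that separates $a$ from $c$. This cycle meets none of the four clusters of the boundary condition, again since $b\notin A_L\cup A_R$. But the union of these clusters is connected and adjacent to both $a$ and $c$, a contradiction.

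Hence $c$ is black, and the white corner of $A_{X'}\setminus\{a\}$ is $d$. Thus $a,b,c$ is not the arc $X'$, so $b$ is unattached. The contact is then counted in \eqref{eq:event} with $u=c$.
\end{proof}

Our path in the parameter plane is given, for $t\in[0,1]$, by
\begin{align}\label{eq:path}
 s=\frac{1-t}2,\qquad p=\frac{1+w}2,\qquad w=w(t):=0.155\,t-0.015\,t^2 .
\end{align}
It runs from $(\frac12,\frac12)$ to $(0.57,0)$. Along it, $0.14\,t\le w\le0.155\,t$ and $m=(1+wt)/2$. Put
\[
 \theta:=0.7+0.056\,t,\qquad \tilde J_f:=J_f-\frac{2(1+2m)}{pq}I_f,\qquad \tilde S_f:=S_f-\frac{2(1+m)}{pq}I_f .
\]

\begin{prop}\label{prop:lower}
Along the path \eqref{eq:path}, every boundary condition of a quadrilateral satisfies $\tilde J_f\le\theta\tilde S_f$.
\end{prop}

\begin{proof}
We may assume that the boundary condition is active. Suppose first that its arc lengths occur in Table~\ref{tab:quad}. If some corner is unattached, then $I_f=0$, and we mark the type by a circle. From \eqref{eq:event} we find $(j,j^*)=(2+2x,\,3+x)$ for $\tP^\circ$, $(j,j^*)=(4,\,2+2x)$ for $\tQ^\circ$, and $j,j^*\le2$ for $\tD^\circ$.

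Let $h(p)$ be the conditional probability of a black crossing when the centre is white. With a random centre this probability is $h(p)+s\iota p^2q^2$, and its derivative in $p$ is $S_f$. Hence $\tilde S_f=h'(p)-2\iota pq(1+p)$. Together with Lemma~\ref{lem:exact} this gives
\[
\begin{array}{l|l|l|l}
\text{type}&h(p)&\tilde J_f&\tilde S_f\\ \hline
\tW&2p^2-p^4&0&0\\
\tD&2p^3-p^4&2pq(p-q)&2p(p-q^2)\\
\tP&p^2+p^3-p^4&p^2q(2+r)&p^2(1+2q)\\
\tQ&2p^2-p^3&2pq^2&p(p+2q^2)\\
\tD^\circ&p^2&\le2pq&2p\\
\tP^\circ&2p^2-p^3&pq(4-2rq-sp)&p(1+3q)\\
\tQ^\circ&2p^2-p^3&pq(4-2sp)&p(1+3q)
\end{array}
\]
The dual types are obtained by exchanging $p$ with $q$ and $r$ with $s$.

Recall that $\frac12\le p\le0.57$. For $\tD^*$ we have $\tilde J_f\le0\le\tilde S_f$. For $\tD$, $\tD^\circ$, $\tD^{\circ*}$, $\tQ$, $\tQ^*$ and $\tP^*$ the ratio $\tilde J_f/\tilde S_f$ is below $0.67$. For $\tP$ it is at most $(2+r)/4=(5+t)/8\le\theta$.

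By concavity, $q/(1+3q)\le0.2-0.08w$ and $p/(1+3p)\le0.2+0.08w$. So the ratio for $\tQ^\circ$ is at most
\[
 (0.2-0.08w)\big(4-(1-t)p\big)\le0.7+0.1t-0.32w\le\theta .
\]
The ratio for $\tP^\circ$ is smaller, since $2rq\ge sp$. As $2rq\ge\frac12$, the ratio for $\tQ^{\circ*}$ is at most $3.5\,(0.2+0.08w)\le\theta$. For $\tP^{\circ*}$ it equals
\[
 \frac{p}{1+3p}\big(3+p-s(3p-1)\big)\le0.2104\,(3.32+t/4)\le\theta .
\]

Two cases remain, both with $I_f=0$. In these cases at most one contact at a corner $a$ lies in $f$. Indeed, with two contacts the corners $b$ and $d$ would be anchored to opposite terminals, and giving $a$ the other colour would make $z$ pivotal. We combine this with the observation preceding \eqref{eq:onecorner}.

If two consecutive arcs have length $0$, then one corner lies in all four sets $A_X$ and decides the crossing alone. Hence $S_f=1$ and $J_f\le pq(2+m)<0.65$.

Otherwise the lengths are $(0,1,0,3)$ up to reflection and duality. For these lengths a black crossing exists exactly when two adjacent corners $a,b$ are black. Given that $b$ is black, a contact at $a$ in $f$ requires that $d$ is white, or that $d$ is black and $c,z$ are white. The same applies to $b$, and so $J_f/S_f\le q+pqr\le(5+t)/8\le\theta$. In the dual case the ratio is at most $p+pqs<0.7$.
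\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
The upper bound is part of Theorem~\ref{thm:main}. For the lower bound let $\sD=[1,n]^2$, with its corners marked. By symmetry, $\Theta(\frac12,\frac12)=\frac12$.

A site $v$ lies in $\nu_v\in\{1,2,4\}$ faces and in $4-\nu_v$ outer triangles. If it is pivotal, at least $\nu_v$ of its contacts therefore lie in faces. This gives
\[
 \sum_f\E J_f\ge\sum_v\nu_v\pi_v=\sum_f\E S_f .
\]
Put $K:=1/(1-\theta)$. Taking expectations in Proposition~\ref{prop:lower} and summing over $f$, we obtain
\[
 \sum_v\nu_v\pi_v\le\frac{2\,(1+(K+1)m)}{pq}\,\partial_s\Theta .
\]
By \eqref{eq:bd}, the left side is at least $4\,\partial_p\Theta-6/q\ge4\,\partial_p\Theta-14$. Hence
\begin{align}\label{eq:lowerdiff}
 \partial_p\Theta\le\frac{2+(K+1)(1+wt)}{1-w^2}\,\partial_s\Theta+\frac72 .
\end{align}

Both $K$ and $w^2$ are convex in $t$. Therefore $K\le3.34+0.76t$, $w^2\le0.0196\,t$ and $ww'\le0.0175$. It follows that
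\begin{align*}
 w'\big(2+(K+1)(1+wt)\big)+w^2
 &\le(0.155-0.03t)(6.34+0.76t)+0.08925\,t+0.0196\,t\\
 &=0.9827+0.03645\,t-0.0228\,t^2<1 .
\end{align*}
By \eqref{eq:lowerdiff}, the derivative $\frac12(w'\partial_p\Theta-\partial_s\Theta)$ of $\Theta$ along the path is at most $\frac74w'$. Thus $\Theta(0.57,0)\le\frac12+\frac74\cdot0.14<\frac34$ for every $n$.

Consequently the white sites, which have density $0.43$, cross $\sD$ in the matching lattice with probability at least $\frac14$. This excludes exponential decay, so the matching lattice has threshold at most $0.43$. Now \eqref{eq:matching} gives $p_c(\Z^2)\ge0.57$.
\end{proof}

\section{Proof of Propositions~\ref{prop:rich} and \ref{prop:good}}\label{sec:last}

In this section all faces are quadrilaterals. By convexity, two opposite corners of a face are not adjacent and lie in no other common face. If $f$ has type $\tD^*$, we name its corners so that
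\[
 A_T=\{a\},\qquad A_L=\{a,b,c\},\qquad A_B=\{c\},\qquad A_R=\{c,d,a\}.
\]

\begin{proof}[Proof of Proposition~\ref{prop:rich}]
We count the rich contacts that belong to the pair of terminals $B,L$. The other three pairs are obtained by reflection. Let $f$ have a boundary condition $\xi$ of type $\tD^*$, with clusters $C_X$. For a face $g\ne f$ at $a$, we write $z_g$ for its centre and $a,x_1,y,x_2$ for its corners. The notation is chosen so that $x_1,z_g,x_2$ follow each other around $a$ in the rotational sense of $B,L,T,R$.

Call $\xi$ \emph{exceptional} if there is such a face $g$ with the following two properties:
\begin{itemize}
\item[(a)] $z_g$ is the only neighbour of $a$ in $C_L$;
\item[(b)] every path in $C_T$ from $T$ to a neighbour of $a$ contains $x_2$.
\end{itemize}
Let $E_f$ be the event that $f$ has type $\tD^*$, that $b$ and $c$ are white, and that at least one of $z,d$ is white. Given $\xi$, it has probability $q^2(1-ps)$. On $E_f$ the site $a$ is pivotal, $b$ is anchored to $B$, and the clusters of $L$ and $T$ in $H-a$ are still $C_L$ and $C_T$. Let $\tau$ be the contact at $a$ that belongs to $B,L$.

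\smallskip
\emph{Step 1. On $E_f$ the contact $\tau$ is rich, unless $\xi$ is exceptional.} Since $\tau$ has a vertex in $C_L$, it does not lie in $f$. Outer triangles are rich, so assume that $\tau$ lies in a face $g\neq f$.

We first show that $a\in A_B(g)$. There is a white path from $B$ through $C_B$ to $c$ and on to $z$ or $d$. It suffices to check that the block of $g$ contains neither $c$ nor $d$ nor a vertex of $C_B$.

It does not contain $c$, by convexity. The neighbours of $a$ outside the block of $f$, listed from $b$ to $d$, run through the sectors $L,T,R$ of $\xi$ in this order and meet each of them. So the last two are not in $C_L$, and $g$ is not the face across the edge $ad$. Hence $d$ is not a corner of $g$. The vertices $x_1,z_g,x_2$ are not in $C_B$, because $a\notin A_B(f)$. Finally, suppose that $y\in C_B$. The vertex of $\tau$ that is anchored to $B$ is adjacent to both $a$ and $y$. It would either belong to $C_B$, or be a corner of $f$ other than $c$ that is adjacent to $C_B$. Both contradict $A_B(f)=\{c\}$. Thus $a\in A_B(g)$.

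Now consider the sectors of the pivotal site $a$. The interval of sector $B$ ends at $\tau$ and contains $b$, so it does not consist of $z_g$ alone. Hence it contains $x_1$. Opposite sectors are not adjacent, so none of $x_1,y,z_g$ lies in $C_T$.

If $\tau$ is not rich, then $a\notin A_T(g)$. Every path in $C_T$ from $T$ to a neighbour of $a$ then meets the block of $g$, necessarily in $x_2$. This is (b). In particular $x_2$ lies in sector $T$, so the interval of sector $L$ is $\{z_g\}$. This is (a).

\smallskip
\emph{Step 2. Different faces give different contacts.} Suppose that $E_f$ and $E_{f'}$ both occur, with $f\ne f'$ and with the same corner $a$. The opposite corners $c$ and $c'$ are distinct. Take a shortest white path in $H-a$ from $B$ to $\{c,c'\}$. By symmetry we may assume that it ends at $c$. Extend it through $b$ to $a$. The extended walk avoids $c'$, and the first corner of $f'$ on it belongs to $A_B(f')$. This contradicts $A_B(f')=\{c'\}$.

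\smallskip
\emph{Step 3. Exceptional boundary conditions.} Let $\xi$ be exceptional, and obtain $\xi'$ by making $z_g$ white. By (a), the vertices $x_1$ and $x_2$ are not in $C_L$. So $y$ is the only neighbour of $z_g$ in $C_L$, and the new cluster of $L$ is $C_L\setminus\{z_g\}$. A corner of $f$ other than $a$ that is adjacent to $z_g$ is also adjacent to $y$. Hence $A_L=\{b,c\}$ for $\xi'$. The set $A_R$ is unchanged, and $A_T,A_B$ can only grow. By Lemma~\ref{lem:arcs}(i), $\xi'$ has type $\tP^*$, with arc lengths exactly $(1,1,2,0)$.

The map $\xi\mapsto\xi'$ is injective. To see this, note that $\xi'$ determines $a$ as the only corner in $A_T\cap A_R$. Follow any white path in $\xi'$ from $T$ until it first reaches a neighbour of $a$. This neighbour is not $z_g$, because $y$ is black. So the path is also white in $\xi$, and by (b) it ends at $x_2$. The edge $ax_2$ and the rotational sense determine $g$.

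Since $\P(\xi)=(s/r)\P(\xi')\le\P(\xi')$, the exceptional boundary conditions of $f$ have total probability at most that of type $\tP^*$ with arc lengths $(1,1,2,0)$.

\smallskip
By the three steps, the expected number of rich contacts that belong to $B,L$ is at least
\[
 q^2(1-ps)\sum_f\Big(\P(f\text{ has type }\tD^*)-\P\big(f\text{ has type }\tP^*\text{ with lengths }(1,1,2,0)\big)\Big).
\]
The four pairs of consecutive terminals correspond to the four distinct reflections of $(1,1,2,0)$. Adding the four inequalities completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
We use a local modification in the manner of \cite{AG91}. Let $\Delta$ be the maximal degree of $\sD$. In the given range, each site and each centre takes either colour with probability at least $\frac14$.

If the centre $z$ is pivotal and is given the colour of a corner $v$, then $v$ is pivotal by Lemma~\ref{lem:arcs}. Hence $\pi_z\le4\pi_v$. By \eqref{eq:bd}, the faces with a corner on $\partial\sD$ contribute at most $24\Delta$ to $\partial_s\Theta$.

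Let $f$ be any other face, and let $N$ be the set of vertices outside its block that are adjacent to a corner. Then $|N|\le8\Delta$, and $N$ contains no terminal. We show that a boundary condition of type $\tW$, $\tD$ or $\tD^*$ can be made good by changing colours in $N$ only. This implies $\pi_z\le\P(I_f>0)\le C\,\P(f\text{ is good})$ with $C=C(\Delta)$, and hence the proposition. By the symmetry between the colours it suffices to treat $\tW$ and $\tD^*$.

Follow a black path from $L$ up to its first vertex $y$ in $N$, and make all other vertices of $N\cap C_L$ white. The new set $A_L$ consists of the corners adjacent to $y$, and it contains no two consecutive corners. If $y$ is a site, this holds because the graph of $\sD$ is bipartite. If $y$ were the centre of a face sharing an edge with $f$, then its predecessor on the path would already lie in $N$.

The set $A_R$ is unchanged, and $A_T,A_B$ can only grow. So the new boundary condition is active and has $|A_L|<|A_R|$, which excludes the types $\tW$, $\tD$ and $\tD^*$. If it has $I_f>0$, it is good. By Lemma~\ref{lem:arcs}(iii), this is the case unless the old type was $\tD^*$ and now $b\notin A_L$. In that situation $a$ or $c$ lies in $A_L$, say $a$. If $c,z$ are white and $d$ is black, then $adz$ is a contact at $a$. Hence $J_f>0$, and the face is good.
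\end{proof}

\end{document}
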